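\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathcal E}
\def\1{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Recovery of a Potential from a Single Propagator]{H\"older Stable Recovery of a Time-Dependent Potential from a Single Schr\"odinger Propagator, and the Endpoint Strichartz Estimate for Orthonormal Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the operator which sends the initial state of the Schr\"odinger equation in $\R^n$, $n\geq2$, to the state at one later time. We show that it determines a time-dependent potential H\"older-stably, where only logarithmic stability was known. For compactly supported potentials in $H^s$, $s>\frac n2+1$, the optimal exponent is $\frac{2s}{2s+3}$. The singular values of the difference of two such operators obey a Weyl law, with a coefficient given by ray transforms on the time slices. The matching upper bound proves, for every $n\geq2$, the conjectured endpoint Strichartz estimate for orthonormal functions.
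\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the Problem}
Let $n\geq2$ and $T>0$. For $a\in[n+1,\infty)$ define $b$ by $\frac2a+\frac nb=2$, and put
\[X_a=L^a(\R;L^b(\R^n)),\qquad X=X_{n+1}=L^{n+1}\big(\R;L^{\frac{n+1}2}(\R^n)\big).\]
Functions on $(0,T)\times\R^n$ are always extended by zero. For such a function $q\in X$, possibly complex-valued, consider the problem
\begin{equation}\label{ivp}
i\partial_tu+\Delta u+q(t,x)u=0\ \text{ in }(0,T)\times\R^n,\qquad u(0,\cdot)=f\in L^2(\R^n).
\end{equation}
It is well posed (see Section \ref{s2}), and the \emph{initial-to-final-state map} $U_qf=u(T,\cdot)$ is bounded on $L^2(\R^n)$. Nothing is observed for $0<t<T$. Our first question is whether $U_q$ nevertheless determines $q$ H\"older-stably.

The linearization of $q\mapsto e^{-iT\Delta}U_q$ at zero is $iA_q$, where
\[A_q=\int_\R e^{-it\Delta}q(t,\cdot)e^{it\Delta}\,dt.\]
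To treat rough potentials we need to know how fast the singular values of $A_q$ decay. This is our second question. By duality, it concerns the Strichartz estimates
\begin{equation}\label{ons}
\Big\|\sum_k\nu_k|e^{it\Delta}f_k|^2\Big\|_{L^p(\R;L^r(\R^n))}\leq C\norm{\nu}_{\ell^\beta},\qquad \frac2p+\frac nr=n,
\end{equation}
for orthonormal systems $(f_k)$ in $L^2(\R^n)$. The space $X$ corresponds to the endpoint $(p,r)=\big(\frac{n+1}n,\frac{n+1}{n-1}\big)$.

\subsection{History of the Problem}
The inverse problem was formulated by Caro and Ruiz \cite{CR}, who proved uniqueness for bounded time-dependent potentials with super-exponential decay. For time-independent potentials, $L^1$-type decay is enough and singularities are allowed \cite{CCPZ}. Stability was recently studied by Ca\~nizares and Zacharopoulos \cite{CZ}. They obtained H\"older estimates for time-independent potentials, and an estimate of logarithmic type for time-dependent ones. Related uniqueness results for scattering data include the high-velocity method of Enss and Weder \cite{EW} and the work of Jia \cite{J}.

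Estimate \eqref{ons} with the optimal exponent $\beta=\frac{2r}{r+1}$ was proved by Frank, Lewin, Lieb and Seiringer \cite{FLLS} for $r\leq1+\frac2n$, and by Frank and Sabin \cite{FS} for $r<\frac{n+1}{n-1}$. At the endpoint this exponent equals $p$, and the estimate fails \cite{FLLS}. For $1<p\leq\frac{n+1}n$ the estimate holds if $\beta<p$ and fails if $\beta>p$; see \cite{FS2,BHLNS}. It has been conjectured that the endpoint estimate holds with the Lorentz space $\ell^{p,1}$ in place of $\ell^p$. The question goes back to \cite{FLLS}, and the conjecture is recorded in \cite{BHLNS}, where it is disproved for $n=1$. We know of no earlier proof of it for any $n\geq2$, nor of \eqref{ons} with $\beta=p$ for $1<p<\frac{n+1}n$.

We approach these questions through an idea which Kian and Tetlow \cite{KT}, following Kian and Soccorsi \cite{KS}, used for the Dirichlet-to-Neumann map. A geometric optics solution with phase $\lambda(\psi(x)-\lambda t)$ crosses a bounded region in a time of order $\lambda^{-1}$. Time is therefore only a parameter in its amplitude, and such solutions measure the ray transform of $q(t,\cdot)$ separately for each $t$. Since the phase is real, the cost is only a power of $\lambda$.

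\subsection{Main Results}
We write $\norm\cdot$ for the operator norm and $\sigma_1(L)\geq\sigma_2(L)\geq\cdots$ for the singular values of a compact operator $L$. The ray transform $I_0$ is recalled in Definition \ref{d1}.

\begin{theorem}\label{T1}
(Endpoint Strichartz Estimate): Let $n\geq2$. Then
\begin{equation}\label{weak}
\sigma_k(A_q)\leq C_nk^{-\frac1{n+1}}\norm q_X,\qquad q\in X,\ k\geq1,
\end{equation}
and $\sum_k\sigma_k(A_q)^a\leq C_{n,a}\norm q_{X_a}^a$ for $n+1<a<\infty$. Consequently, for every orthonormal system,
\begin{equation}\label{conj}
\Big\|\sum_k\nu_k|e^{it\Delta}f_k|^2\Big\|_{L^{\frac{n+1}n}(\R;L^{\frac{n+1}{n-1}}(\R^n))}\leq C_n\norm\nu_{\ell^{\frac{n+1}n,1}},
\end{equation}
and \eqref{ons} holds with $\beta=p$ whenever $1<p<\frac{n+1}n$.
\end{theorem}

In the next three theorems $q_1,q_2$ are potentials on $(0,T)\times\R^n$.

\begin{theorem}\label{T2}
(Recovery of the Ray Transform): For $q\in X$ put
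\[\mathcal J(q)=\frac1{(n+1)(4\pi)^n}\int_\R\int_{S^{n-1}}\int_{\theta^\perp}|I_0q(t,y,\theta)|^{n+1}\,dy\,d\theta\,dt.\]
Then $k\,\sigma_k(A_q)^{n+1}\to\mathcal J(q)$ as $k\to\infty$. Moreover, for all $q_1,q_2\in X$,
\begin{equation}\label{weyl}
\lim_{k\to\infty}k\,\sigma_k(U_{q_1}-U_{q_2})^{n+1}=\mathcal J(q_1-q_2).
\end{equation}
\end{theorem}

Since $\mathcal J(q)>0$ for $q\neq0$, the rate of decay in \eqref{weak} is attained by every nonzero potential. Likewise, $\sum_k\sigma_k(U_{q_1}-U_{q_2})^{n+1}$ is finite only if $q_1=q_2$.

\begin{theorem}\label{T3}
(Stable Recovery of Rough Potentials): Assume that
\[\norm{q_1}_X+\norm{q_2}_X+\norm{q_1-q_2}_{L^1(\R^{1+n})}+\norm{q_1-q_2}_{L^2(\R^{1+n})}\leq B.\]
Then for every $\vartheta\in(0,\frac14)$ there is $C=C(n,B,\vartheta)$ such that
\[\norm{q_1-q_2}_{H^{-1}(\R^{1+n})}\leq C\norm{U_{q_1}-U_{q_2}}^\vartheta.\]
\end{theorem}

\begin{theorem}\label{T4}
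(The Optimal H\"older Exponent): Let $s>\frac n2+1$ and $B,R>0$, and write $H^s=H^s((0,T)\times\R^n)$. Assume that $q_j(t,x)=0$ for $|x|\geq R$ and that $\norm{q_j}_{H^s}\leq B$, $j=1,2$. Then
\begin{equation}\label{sharp}
\norm{q_1-q_2}_{L^2}\leq C\norm{U_{q_1}-U_{q_2}}^{\frac{2s}{2s+3}}\norm{q_1-q_2}_{H^s}^{\frac3{2s+3}},
\end{equation}
with $C=C(n,s,T,R,B)$. If $\vartheta>\frac{2s}{2s+3}$, no estimate $\norm{q_1-q_2}_{L^2}\leq C\norm{U_{q_1}-U_{q_2}}^\vartheta$ holds on this class, even for $q_2=0$ and real $q_1\in C_0^\infty((0,T)\times\R^n)$.
\end{theorem}

Theorem \ref{T3} replaces the logarithmic modulus of \cite{CZ} by a power. It also replaces super-exponential decay by integrability and allows unbounded potentials. We do not claim that its exponent is optimal. None of the theorems requires smallness.

A rough potential can resonate with an individual geometric optics solution, so we do not use these solutions one at a time as in \cite{KT}. Instead we average over all those of frequency about $\lambda$ by taking traces. Roughly $\lambda^{n+1}$ independent solutions of this frequency meet a bounded region of space-time, and each contributes a signal of size $\lambda^{-1}$. This count explains the rate in \eqref{weak}. Multiple scattering turns out to have singular values $O(k^{-2/(n+1)})$, so it is negligible on average.

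Several tools come from elsewhere. In the proof of Theorem \ref{T1} the crossing time only suggests where to cut the time integral. The argument itself combines a splitting in the manner of Cwikel \cite{Cw} with dyadic and atomic decompositions as in Keel and Tao \cite{KeT}. Its main step is the off-diagonal gain in Lemma \ref{L1}. The method of moments in Lemma \ref{L6} has a stationary precedent in Bulger and Pushnitski \cite{BP}. The role of high velocities at the endpoint of the kinetic transport equation appears in \cite{BBGL}.

Section \ref{s2} fixes notation, and Section \ref{s3} proves Theorem \ref{T1}. The averages over geometric optics solutions are computed in Section \ref{s4}. Theorems \ref{T2}, \ref{T3} and \ref{T4} follow in Sections \ref{s5}, \ref{s6} and \ref{s7}.

\section{Notations}\label{s2}
We put $\jb x=(1+|x|^2)^{1/2}$, $D=-i\nabla_x$ and $\hat q(\tau,\zeta)=\int e^{-it\tau-ix\cdot\zeta}q\,dx\,dt$. For an operator $L$ we write $\norm L_r=(\sum_k\sigma_k(L)^r)^{1/r}$ and $N(h;L)=\#\{k:\sigma_k(L)>h\}$. Norms of functions always carry the name of the space. We use the standard inequalities \cite{Si}
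\begin{equation}\label{fan}
\begin{gathered}
\sigma_{k+l-1}(L+M)\leq\sigma_k(L)+\sigma_l(M),\qquad\sigma_{k+l-1}(LM)\leq\sigma_k(L)\sigma_l(M),\\
N(h+h';L+M)\leq N(h;L)+N(h';M),\qquad|\tr(LM)|\leq\sum_k\sigma_k(L)\sigma_k(M).
\end{gathered}
\end{equation}

Let $(\E f)(t)=e^{it\Delta}f$, so that $A_q=\E^*q\E$. For a bounded function $\kappa$ on $\R$ let
\[(K_\kappa F)(t)=\int_\R\kappa(t-t')e^{i(t-t')\Delta}F(t')\,dt'.\]
On $L^2(\R^{1+n})$ we have $\norm{K_\kappa}\leq\norm\kappa_{L^1}$. Note that $K_1=\E\E^*$. We write $G$ for $K_\kappa$ with $\kappa=\1_{(0,\infty)}$.

Let $Y_a=L^{2a'}(\R;L^{2b'}(\R^n))$, where $a',b'$ are the conjugate exponents of $a,b$. The classical non-endpoint Strichartz estimates (see \cite{KeT}) state that $\E:L^2\to Y_a$ and $K_1,G:Y_a'\to Y_a$ are bounded. If $|W|^2\in X_a$, then multiplication by $W$ maps $Y_a$ to $L^2(\R^{1+n})$, and $L^2(\R^{1+n})$ to $Y_a'$.

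Suppose that $\norm q_X\leq B$. Cutting $\R$ into finitely many intervals on which the norm of $q$ is small, we see that $1-iGq$ is invertible on $Y_{n+1}$, with inverse bounded by $C(n,B)$. The solution of \eqref{ivp} is $u=(1-iGq)^{-1}\E f$. Hence
\begin{equation}\label{S}
S_q:=e^{-iT\Delta}U_q=1+i\E^*q(1-iGq)^{-1}\E.
\end{equation}
The operators $S_{q_1}-S_{q_2}$ and $U_{q_1}-U_{q_2}$ have the same singular values.

\begin{definition}\label{d1}
The ray transform of $q$ on the time slices is
\[I_0q(t,y,\theta)=\int_\R q(t,y+r\theta)\,dr,\qquad\theta\in S^{n-1},\ y\in\theta^\perp.\]
\end{definition}

The ray transform on $\R^n$ is bounded from $L^{\frac{n+1}2}$ to $L^{n+1}$ \cite{Ch}, so $\mathcal J$ is continuous on $X$. It is also injective on $L^{\frac{n+1}2}$, because $I_0^*I_0$ is a multiple of the Riesz potential $|D|^{-1}$ and $1<\frac{n+1}2<n$.

\section{The Endpoint Estimate}\label{s3}

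\begin{definition}
Let $\alpha=(j,l)\in\Z^2$. A measurable set $E\subset\R^{1+n}$ has type $\alpha$ if it is contained in $J\times\R^n$ for some set $J$ with $|J|\leq2^{j+1}$, and each of its time slices has measure at most $2^{l+1}$. We put $\omega_\alpha=2^{j+2l}$.
\end{definition}

\begin{lemma}\label{L1}
Let $E,E'$ have types $\alpha=(j,l)$ and $\alpha'=(j',l')$. Let $|\kappa|\leq1$, with $\kappa$ supported in $\{\delta\leq|t|\leq2\delta\}$, and put $L=\1_EK_\kappa\1_{E'}$. There are $C,\varepsilon>0$, depending only on $n$, such that
\begin{align}
\norm L&\leq C\min\big(\delta,2^{(l+l')/n}\big),\label{op}\\
\norm L_{5/2}^{5/2}&\leq C\delta^{\frac32-n}(\omega_\alpha\omega_{\alpha'})^{\frac12}2^{-\varepsilon|\alpha-\alpha'|}.\label{gain}
\end{align}
\end{lemma}

\begin{proof}
We have $\norm L\leq\norm\kappa_{L^1}\leq2\delta$. The kernel of $e^{it\Delta}$ has modulus $|4\pi t|^{-n/2}$. Bounding $e^{i(t-t')\Delta}$ between two slices by its Hilbert--Schmidt norm, we also get $\norm L\leq C\delta^{1-\frac n2}2^{(l+l')/2}$. As $n\geq2$, these two bounds give \eqref{op}.

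The same kernel bound gives
\begin{equation}\label{hs}
\norm L_2^2\leq C\delta^{1-n}2^{l+l'+\min(j,j')}=C\delta^{1-n}(\omega_\alpha\omega_{\alpha'})^{\frac12}2^{-\frac12|j-j'|}.
\end{equation}
This has no gain in $l-l'$, and we look for one in a higher Schatten class. Put $d=n+2$. Taking $E'=E$ in \eqref{hs}, we find
\begin{equation}\label{diag}
\norm{\1_EK_\kappa\1_E}_d^d\leq(2\delta)^n\norm{\1_EK_\kappa\1_E}_2^2\leq C\delta\omega_\alpha.
\end{equation}
Now $K_\kappa K_\kappa^*=K_{\kappa*\tilde\kappa}$, where $\tilde\kappa(t)=\overline{\kappa(-t)}$. The function $\kappa*\tilde\kappa$ is bounded by $2\delta$ and supported in $[-4\delta,4\delta]$. We cut it into dyadic pieces and apply \eqref{diag} to each, obtaining
\[\norm{\1_EK_\kappa K_\kappa^*\1_E}_d\leq C\delta\sum_{m\geq-1}(2^{-m}\delta\omega_\alpha)^{1/d}\leq C\delta(\delta\omega_\alpha)^{1/d}.\]
Thus $\norm L_{2d}^{2d}\leq\norm{\1_EK_\kappa}_{2d}^{2d}\leq C\delta^{d+1}\omega_\alpha$. The same argument applies to $L^*$. Since $d+1=2d-n-1$, we conclude that
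\begin{equation}\label{high}
\norm L_{2d}^{2d}\leq C\delta^{2d-n-1}\min(\omega_\alpha,\omega_{\alpha'})=C\delta^{2d-n-1}(\omega_\alpha\omega_{\alpha'})^{\frac12}2^{-\frac12|j-j'+2(l-l')|}.
\end{equation}
Write $\frac52=2(1-\eta)+2d\eta$ with $0<\eta<1$. H\"older's inequality gives $\norm L_{5/2}^{5/2}\leq(\norm L_2^2)^{1-\eta}(\norm L_{2d}^{2d})^\eta$. Then \eqref{gain} follows from \eqref{hs} and \eqref{high}, because $|j-j'|+|j-j'+2(l-l')|\geq c|\alpha-\alpha'|$.
\end{proof}

\begin{lemma}\label{L2}
Let $K$ be $K_1$ or $G$, and let $W\geq0$ with $W^2\in X_a$. If $a=n+1$, then
\[\sigma_k(WKW)\leq Ck^{-\frac1{n+1}}\norm{W^2}_X.\]
If $n+1<a<\infty$, then $\norm{WKW}_a\leq C\norm{W^2}_{X_a}$.
\end{lemma}

\begin{proof}
\emph{Decomposition of $W$.} Let $f\geq0$ belong to $L^r$ with $r<\infty$, and let $f^*$ be its decreasing rearrangement. The sets $\{f^*(2^{l+1})<f\leq f^*(2^l)\}$, $l\in\Z$, are disjoint, have measure at most $2^{l+1}$, and cover $\{f>0\}$ up to a null set. Moreover $\sum_l2^lf^*(2^l)^r\leq2\int f^r$.

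We apply this to $W(t,\cdot)$ with $r=2b$, obtaining heights $w_l(t)=W(t,\cdot)^*(2^l)$ and sets $E_l(t)\subset\R^n$. We apply it again to each $w_l$ with $r=2a$, obtaining heights $c_{j,l}=w_l^*(2^j)$ and sets $J_{j,l}\subset\R$. The sets
\[E_\alpha=\{(t,x):t\in J_{j,l},\ x\in E_l(t)\},\qquad\alpha=(j,l),\]
are disjoint and cover $\{W>0\}$ up to a null set. The set $E_\alpha$ has type $\alpha$, and $W\leq c_\alpha$ on it. Put $m_\alpha=c_\alpha^a2^{(j+la/b)/2}$. Since $a/b=2(a-1)/n\geq1$, we have
\begin{equation}\label{atoms}
\mathfrak m:=\sum_\alpha m_\alpha^2\leq2\int_\R\sum_l\big(2^lw_l(t)^{2b}\big)^{a/b}dt\leq C\norm{W^2}_{X_a}^a.
\end{equation}

The restrictions of $W$ to increasing finite unions of the $E_\alpha$ converge to $W$ in $L^{2a}(\R;L^{2b})$. By the Strichartz estimates the corresponding operators converge in norm, and so each singular value converges. Each restriction is the product of $\sum c_\alpha\1_{E_\alpha}$ with a function bounded by one. It therefore suffices to estimate
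\[L=\sum_{\alpha,\alpha'}L_{\alpha\alpha'},\qquad L_{\alpha\alpha'}=c_\alpha c_{\alpha'}\1_{E_\alpha}K\1_{E_{\alpha'}},\]
in terms of $\mathfrak m$, where the indices run over a finite set on which $c_\alpha>0$.

\emph{Summation of blocks.} Suppose that operators $M_{\alpha\alpha'}:L^2(E_{\alpha'})\to L^2(E_\alpha)$ satisfy
$\norm{M_{\alpha\alpha'}}_r^r\leq\Lambda m_\alpha m_{\alpha'}2^{-\varepsilon|\alpha-\alpha'|/2}$ for some $r\geq1$. Then
\begin{equation}\label{blocks}
\Big\|\sum_{\alpha,\alpha'}M_{\alpha\alpha'}\Big\|_r^r\leq C\Lambda\mathfrak m.
\end{equation}
Indeed, for fixed $v\in\Z^2$ the sum $\sum_\alpha M_{\alpha,\alpha+v}$ is an orthogonal direct sum. By the Cauchy--Schwarz inequality, the $r$-th power of its norm is at most $\Lambda\mathfrak m2^{-\varepsilon|v|/2}$. We then sum over $v$ by the triangle inequality.

\emph{The case $a=n+1$.} Here $m_\alpha=c_\alpha^{n+1}\omega_\alpha^{1/2}$. For $h>0$ define
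\[\delta_{\alpha\alpha'}=h(c_\alpha c_{\alpha'})^{-1}2^{-\frac\varepsilon{2n}|\alpha-\alpha'|}.\]
Split $L_{\alpha\alpha'}=L'_{\alpha\alpha'}+L''_{\alpha\alpha'}$ according to whether $|t-t'|<\delta_{\alpha\alpha'}$ or not, and let $L'$, $L''$ be the corresponding sums. Since $\norm{L'_{\alpha\alpha'}}\leq2h2^{-\frac\varepsilon{2n}|\alpha-\alpha'|}$, Schur's test gives $\norm{L'}\leq Ch$.

For $L''_{\alpha\alpha'}$ we use \eqref{gain} with $\delta=2^m\delta_{\alpha\alpha'}$, $m\geq0$. The resulting series converges because $n>\frac32$, and we obtain
\[\norm{L''_{\alpha\alpha'}}_{5/2}^{5/2}\leq C(c_\alpha c_{\alpha'})^{\frac52}\delta_{\alpha\alpha'}^{\frac32-n}(\omega_\alpha\omega_{\alpha'})^{\frac12}2^{-\varepsilon|\alpha-\alpha'|}\leq Ch^{\frac32-n}m_\alpha m_{\alpha'}2^{-\frac\varepsilon2|\alpha-\alpha'|}.\]
By \eqref{blocks},
\[\sigma_k(L)\leq\norm{L'}+k^{-\frac25}\norm{L''}_{5/2}\leq Ch+C\big(k^{-1}h^{\frac32-n}\mathfrak m\big)^{\frac25}.\]
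The choice $h=(\mathfrak m/k)^{1/(n+1)}$ gives $\sigma_k(L)\leq Ch$. In view of \eqref{atoms}, this is the first claim.

\emph{The case $a>n+1$.} Put $\delta_0=2^{(l+l')/n}$. By Lemma \ref{L1}, the part $L^\delta_{\alpha\alpha'}$ of $L_{\alpha\alpha'}$ with $\delta\leq|t-t'|<2\delta$ satisfies
\[\norm{L^\delta_{\alpha\alpha'}}_a^a\leq C(c_\alpha c_{\alpha'})^a\min(\delta,\delta_0)^{a-\frac52}\delta^{\frac32-n}(\omega_\alpha\omega_{\alpha'})^{\frac12}2^{-\varepsilon|\alpha-\alpha'|}.\]
For $\delta=2^m\delta_0$ this decays geometrically as $m\to\pm\infty$. Summing over $m$, and using $2+\frac2n(a-n-1)=a/b$, we get $\norm{L_{\alpha\alpha'}}_a^a\leq Cm_\alpha m_{\alpha'}2^{-\varepsilon|\alpha-\alpha'|}$. The second claim now follows from \eqref{blocks} and \eqref{atoms}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Write $q=W\varsigma W$, where $W=|q|^{1/2}$ and $|\varsigma|\leq1$. Then $A_q=(W\E)^*\varsigma(W\E)$ and $\sigma_k(W\E)^2=\sigma_k(WK_1W)$. Thus $\sigma_{2k-1}(A_q)\leq\sigma_k(WK_1W)$, and Lemma \ref{L2} gives both bounds for $A_q$.

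Let $\nu$ be finitely supported, and let $\nu^*$ be the decreasing rearrangement of $|\nu|$. By \eqref{fan},
\[\Big|\int q\sum_k\nu_k|e^{it\Delta}f_k|^2\,dx\,dt\Big|=\Big|\sum_k\nu_k(A_qf_k,f_k)_{L^2}\Big|\leq\sum_k\nu_k^*\sigma_k(A_q).\]
For $a=n+1$ the right hand side is at most $C\norm q_X\sum_k\nu_k^*k^{-1/(n+1)}$, and the last sum is the $\ell^{\frac{n+1}n,1}$ norm of $\nu$. For $a>n+1$ it is at most $C\norm q_{X_a}\norm\nu_{\ell^{a'}}$. We conclude by duality, with $(p,r)=(a',b')$.
\end{proof}

Because Lemma \ref{L2} also covers $G$, it controls multiple scattering.

\begin{lemma}\label{L3}
If $\norm q_X\leq B$, then $S_q=1+iA_q+R_q$, where
\[\sigma_k(R_q)\leq C(n,B)\norm q_X^2\,k^{-\frac2{n+1}}.\]
\end{lemma}

\begin{proof}
With $W,\varsigma$ as above, $M=1+iW(1-iGq)^{-1}GW\varsigma$ is bounded on $L^2(\R^{1+n})$ by $C(n,B)$, and $W(1-iGq)^{-1}\E=MW\E$. By \eqref{S},
\[R_q=-\E^*qGq(1-iGq)^{-1}\E=-(W\E)^*\varsigma\,(WGW)\,\varsigma M(W\E).\]
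The claim follows from Lemma \ref{L2} and \eqref{fan}.
\end{proof}

\section{Geometric Optics Solutions}\label{s4}
For $\xi=\lambda\theta$ with $\theta\in S^{n-1}$, put
\[e_\xi(t,x)=e^{i\lambda(x\cdot\theta-\lambda t)},\qquad\Gamma(\xi)=(-|\xi|^2,\xi).\]
If $q\in X\cap L^1$, then after conjugation by the Fourier transform $A_q$ has the kernel
\begin{equation}\label{ker}
A_q(\xi,\xi')=(2\pi)^{-n}\int q\,e_{\xi'}\overline{e_\xi}\,dx\,dt=(2\pi)^{-n}\hat q\big(\Gamma(\xi)-\Gamma(\xi')\big).
\end{equation}
We introduce
\[\Pi_\lambda=\1_{\{\lambda\leq|D|\leq4\lambda\}},\qquad\Omega_\lambda=\{(\tau,\zeta):|\zeta|\leq\lambda,\ |\tau|\leq\lambda|\zeta|\}.\]
The first lemma computes the mean square of \eqref{ker}. The weight $|\zeta|^{-1}$ in it is, up to a constant, the symbol of $I_0^*I_0$.

\begin{lemma}\label{L4}
There are $c,C>0$, depending only on $n$, such that for $q\in X\cap L^1$ and $\lambda>0$,
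\[\norm{\1_{\{|D|\leq\lambda\}}A_q}_2^2\leq C\lambda^{n-1}\int_{\R^{1+n}}\frac{|\hat q|^2}{|\zeta|}\,d\tau\,d\zeta,\qquad
\norm{\Pi_\lambda A_q\Pi_\lambda}_2^2\geq c\lambda^{n-1}\int_{\Omega_\lambda}\frac{|\hat q|^2}{|\zeta|}\,d\tau\,d\zeta.\]
\end{lemma}

\begin{proof}
In the integral of $|A_q(\xi,\xi')|^2$ put $\zeta=\xi-\xi'$ and $\tau=|\zeta|^2-2\xi\cdot\zeta$. For fixed $(\tau,\zeta)$ the point $\xi$ ranges over a hyperplane, and $d\xi\,d\xi'=(2|\zeta|)^{-1}dS(\xi)\,d\tau\,d\zeta$. The hyperplane meets $\{|\xi|\leq\lambda\}$ in area at most $C\lambda^{n-1}$, which gives the upper bound.

If $(\tau,\zeta)\in\Omega_\lambda$, the hyperplane is at distance at most $\lambda$ from the origin. It then meets $\{2\lambda\leq|\xi|\leq3\lambda\}$ in area at least $c\lambda^{n-1}$, and there $\lambda\leq|\xi'|\leq4\lambda$. This gives the lower bound.
\end{proof}

If $q\in L^2$ vanishes for $|x|\geq R$, then Plancherel's theorem in $t$ and the assumption $n\geq2$ give
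\begin{equation}\label{low}
\sup_\zeta\int|\hat q(\tau,\zeta)|^2d\tau+\int\frac{|\hat q|^2}{|\zeta|}\,d\tau\,d\zeta\leq C(n,R)\norm q_{L^2}^2.
\end{equation}
The next lemma expresses the fact that the crossing time is of order $\lambda^{-1}$.

\begin{lemma}\label{L5}
For $z\in\R^n$, $e\in\R$ and $\rho\geq1$,
\begin{equation}\label{shell}
\int_{\R^n}\jb{|\xi|^2-e}^{-2}\Big\langle\frac{\xi-z}\rho\Big\rangle^{-n-1}d\xi\leq\frac{C_n\rho^{n-1}}{\rho+|z|}.
\end{equation}
Moreover, $\jb DA_q$ is bounded on $L^2(\R^n)$ for every $q\in C_0^\infty(\R^{1+n})$.
\end{lemma}

\begin{proof}
The sphere $\{|\xi|=r\}$ meets the ball $\{|\xi-z|\leq\rho\}$ in area at most $C\min(r,\rho)^{n-1}$, and misses it if $r<|z|-\rho$. This area divided by $r$ is therefore at most $C\rho^{n-1}/(\rho+|z|)$. Using $r^2$ as the variable of integration, we get the same bound for the integral of $\jb{|\xi|^2-e}^{-2}$ over the ball. Summing over the balls of radii $2^m\rho$, $m\geq0$, gives \eqref{shell}.

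For $q\in C_0^\infty$, \eqref{ker} shows that the kernel of $\jb DA_q$ is bounded by
\[C\min(\jb\xi,\jb{\xi'})\jb{|\xi|^2-|\xi'|^2}^{-2}\jb{\xi-\xi'}^{-n-1}.\]
Schur's test and \eqref{shell} with $\rho=1$ complete the proof.
\end{proof}

We now show that at high frequency $A_q$ has the singular value distribution of multiplication by $I_0q/(2|\xi|)$. The variables $z_j$ in the proof are dual to $(t,y)\in\R\times\theta^\perp$, on which the amplitude of a geometric optics solution may depend freely.

\begin{lemma}\label{L6}
Let $q\in C_0^\infty(\R^{1+n})$ and $0<\rho_0<\rho_1$. Put $P_\lambda=\1_{\{\rho_0\lambda\leq|D|\leq\rho_1\lambda\}}$ and $M_\lambda=\lambda P_\lambda A_qP_\lambda$. Then for every $h>0$,
\begin{equation}\label{count}
\lim_{\lambda\to\infty}\frac{N(h;M_\lambda)}{\lambda^{n+1}}=(2\pi)^{-n}\int\int_{\rho_0}^{\rho_1}\1_{\{|I_0q|>2\rho h\}}\,2\rho^n\,d\rho\,dy\,d\theta\,dt.
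\end{equation}
\end{lemma}

\begin{proof}
Let $m\geq1$, and let $g_j$ be $\bar q$ for odd $j$ and $q$ for even $j$. Since $A_q^*=A_{\bar q}$,
\[\tr(M_\lambda^*M_\lambda)^m=\frac{\lambda^{2m}}{(2\pi)^{2mn}}\int\prod_{j=1}^{2m}\hat g_j\big(\Gamma(\xi_j)-\Gamma(\xi_{j+1})\big)\,d\xi_1\cdots d\xi_{2m},\]
where $\xi_{2m+1}=\xi_1$ and $\rho_0\lambda\leq|\xi_j|\leq\rho_1\lambda$. By the rapid decay of $\hat q$, we may restrict to the region where $|\Gamma(\xi_j)-\Gamma(\xi_1)|\leq\lambda^{1/4}$ for all $j$. The error is smaller than any power of $\lambda^{-1}$.

In this region write $\xi_1=\lambda\rho\theta$. Let $z_j=(\tau_j,\zeta_j)$ be the orthogonal projection of $\Gamma(\xi_j)-\Gamma(\xi_1)$ onto $\R\times\theta^\perp$, so that $z_1=z_{2m+1}=0$. Then
\[(\xi_j-\xi_1)\cdot\theta=-\frac{\tau_j+|\xi_j-\xi_1|^2}{2\lambda\rho}=O(\lambda^{-\frac12}).\]
Hence $\Gamma(\xi_j)-\Gamma(\xi_1)=z_j+O(\lambda^{-1/2})$. For $2\leq j\leq2m$ the map $\xi_j\mapsto z_j$ is injective, and
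\[d\xi_j=\frac{dz_j}{2\xi_j\cdot\theta}=(1+o(1))\frac{dz_j}{2\lambda\rho}.\]
The integrand is bounded by $C\prod_{j<2m}\jb{z_j-z_{j+1}}^{-n-1}$. For $\rho_0<\rho<\rho_1$ the range of each $z_j$ exhausts $\R\times\theta^\perp$ as $\lambda\to\infty$. So we may pass to the limit by dominated convergence.

The restriction of $\hat q$ to $\R\times\theta^\perp$ is the Fourier transform of $I_0q(\cdot,\cdot,\theta)$. Therefore
\[\int\prod_{j=1}^{2m}\hat g_j(z_j-z_{j+1})\,dz_2\cdots dz_{2m}=(2\pi)^{n(2m-1)}\int|I_0q(t,y,\theta)|^{2m}\,dy\,dt,\]
and we obtain
\[\lim_{\lambda\to\infty}\frac{\tr(M_\lambda^*M_\lambda)^m}{\lambda^{n+1}}=(2\pi)^{-n}\int\int_{\rho_0}^{\rho_1}\Big(\frac{|I_0q|}{2\rho}\Big)^{2m}2\rho^n\,d\rho\,dy\,d\theta\,dt.\]

Consider the measure which gives mass $\lambda^{-n-1}\sigma_k(M_\lambda)^2$ to each point $\sigma_k(M_\lambda)^2$. By Lemma \ref{L5} these measures are supported in a fixed compact interval. All their moments converge, so they converge weakly. The limit has no atoms in $(0,\infty)$, owing to the integration in $\rho$. Integrating the function $v\mapsto v^{-1}\1_{\{v>h^2\}}$ gives \eqref{count}.
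\end{proof}

\section{Recovery of the Ray Transform}\label{s5}

\begin{proof}[Proof of Theorem \ref{T2}]
For a compact operator $L$, the statement $k\sigma_k(L)^{n+1}\to J$ is equivalent to $\lambda^{-n-1}N(1;\lambda L)\to J$ as $\lambda\to\infty$. We prove the theorem in the latter form.

First let $q\in C_0^\infty$. In the notation of Lemma \ref{L6},
\[\lambda A_q-M_\lambda=\lambda(1-P_\lambda)A_q+\lambda P_\lambda A_q(1-P_\lambda)=L_-+L_+,\]
where $L_-$ and $L_+$ come from the parts $|D|<\rho_0\lambda$ and $|D|>\rho_1\lambda$ of $1-P_\lambda$. Lemmas \ref{L4} and \ref{L5}, applied to $q$ and $\bar q$, give
\[\norm{L_-}_2^2\leq C\rho_0^{n-1}\lambda^{n+1},\qquad\norm{L_+}\leq C\rho_1^{-1}.\]
Fix $\eta\in(0,\frac12)$ and take $\rho_1>C/\eta$. By \eqref{fan},
\[N(1+2\eta;M_\lambda)-C\eta^{-2}\rho_0^{n-1}\lambda^{n+1}\leq N(1;\lambda A_q)\leq N(1-2\eta;M_\lambda)+C\eta^{-2}\rho_0^{n-1}\lambda^{n+1}.\]
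The right hand side of \eqref{count} tends to $h^{-n-1}\mathcal J(q)$ as $\rho_0\to0$ and $\rho_1\to\infty$. We divide by $\lambda^{n+1}$ and let $\lambda\to\infty$, then $\rho_0\to0$ and $\rho_1\to\infty$, and finally $\eta\to0$. This gives $\lambda^{-n-1}N(1;\lambda A_q)\to\mathcal J(q)$.

Now let $q\in X$, and let $L=A_q+L_0$, where $\sigma_k(L_0)=O(k^{-2/(n+1)})$. For $\tilde q\in C_0^\infty$, \eqref{weak} and \eqref{fan} yield
\[\limsup_{\lambda\to\infty}\lambda^{-n-1}N\big(2\eta;\lambda(L-A_{\tilde q})\big)\leq C\eta^{-n-1}\norm{q-\tilde q}_X^{n+1}=:\epsilon.\]
Hence every limit point of $\lambda^{-n-1}N(1;\lambda L)$ lies between $(1+2\eta)^{-n-1}\mathcal J(\tilde q)-\epsilon$ and $(1-2\eta)^{-n-1}\mathcal J(\tilde q)+\epsilon$. Letting $\tilde q\to q$ in $X$ and then $\eta\to0$, we find that the limit is $\mathcal J(q)$.

The choice $L_0=0$ proves the first assertion. By Lemma \ref{L3} we may also take $q=q_1-q_2$ and $L=-i(S_{q_1}-S_{q_2})$, which proves \eqref{weyl}.
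\end{proof}

\section{Stable Determination of Rough Potentials}\label{s6}
In the proofs of the stability estimates we write $q=q_1-q_2$ and $\gamma=\norm{U_{q_1}-U_{q_2}}$. As in \cite{KT}, we test the data against an object built from $q$ itself.

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\lambda\geq2$ and $L=\Pi_\lambda A_q^*\Pi_\lambda$. Since $|e_\xi|=1$, every $W\in L^2(\R^{1+n})$ satisfies
\begin{equation}\label{hsE}
\norm{W\E\Pi_\lambda}_2^2=C_n\lambda^n\norm W_{L^2}^2.
\end{equation}
Taking $W=|q|^{1/2}$, we get $\norm L_1\leq C\lambda^n\norm q_{L^1}$. Theorem \ref{T1} also gives $\sigma_k(L)\leq Ck^{-1/(n+1)}$.

By Lemma \ref{L3}, $iA_q=S_{q_1}-S_{q_2}-L_0$ with $\sigma_k(L_0)\leq Ck^{-2/(n+1)}$. Splitting the last sum in \eqref{fan} at $k=\lambda^{n+1}$, we obtain
\[|\tr(L_0L)|\leq C\sum_{k\leq\lambda^{n+1}}k^{-\frac3{n+1}}+C\lambda^{-2}\norm L_1\leq C\lambda^{n-2}\log\lambda.\]
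Therefore
\[\norm{\Pi_\lambda A_q\Pi_\lambda}_2^2=\tr(A_qL)\leq C\big(\lambda^n\gamma+\lambda^{n-2}\log\lambda\big).\]
Since $1+\tau^2+|\zeta|^2\geq|\zeta|$, Lemma \ref{L4} implies
\[\int_{\Omega_\lambda}\frac{|\hat q|^2}{1+\tau^2+|\zeta|^2}\,d\tau\,d\zeta\leq C\big(\lambda\gamma+\lambda^{-1}\log\lambda\big).\]

It remains to estimate the same integral outside $\Omega_\lambda$. Where $|\zeta|\geq1$ we have $|(\tau,\zeta)|\geq\lambda$, so this part contributes at most $C\lambda^{-2}\norm q_{L^2}^2$. The other part contributes at most
\[\norm q_{L^1}^2\int_{|\zeta|\leq1}\int_{|\tau|>\lambda|\zeta|}\tau^{-2}\,d\tau\,d\zeta\leq C\lambda^{-1}.\]
Thus $\norm q_{H^{-1}}^2\leq C(\lambda\gamma+\lambda^{-1}\log\lambda)$. If $0<\gamma\leq\frac14$ we choose $\lambda=\gamma^{-1/2}$, and if $\gamma=0$ we let $\lambda\to\infty$. For $\gamma>\frac14$ the theorem follows from $\norm q_{L^2}\leq B$.
\end{proof}

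\section{Stable Recovery with the Optimal Exponent}\label{s7}
We now assume the hypotheses of Theorem \ref{T4}, and constants may depend on $n,s,T,R,B$. To reach the optimal exponent we need error terms proportional to $\norm q_{L^2}$.

Since $s>\frac n2+1$, we have
\begin{equation}\label{wiener}
\norm{q_j}_{L^\infty}+\int_0^T\int_{\R^n}\jb\zeta\,|\mathcal F_xq_j(t,\zeta)|\,d\zeta\,dt\leq C,
\end{equation}
where $\mathcal F_x$ is the Fourier transform in $x$. Put
\[Q=(0,T)\times\{|x|<R\},\qquad G_Q=\1_QG\1_Q,\qquad E_\lambda=\1_Q\E\Pi_\lambda.\]
Choose $\chi\in C_0^\infty(\R^{1+n})$ with $\chi\geq\1_Q$. For $\lambda>0$, Lemma \ref{L5} gives
\begin{equation}\label{smooth}
\norm{\1_Q\E\1_{\{|D|\geq\lambda\}}}^2\leq\norm{\1_{\{|D|\geq\lambda\}}A_\chi\1_{\{|D|\geq\lambda\}}}\leq C\lambda^{-1}.
\end{equation}

\begin{lemma}\label{L7}
For $\lambda\geq1$ we have $\norm{\Pi_\lambda(S_{q_1}-S_{q_2}-iA_q)\Pi_\lambda}_2\leq C\lambda^{\frac n2-1}\norm q_{L^2}$.
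\end{lemma}

\begin{proof}
The $m$-th powers of the Volterra operators $G_Qq_j$ and $q_jG_Q$ on $L^2(Q)$ have norm at most $(T\norm{q_j}_{L^\infty})^m/m!$. So the inverses below are bounded by $C$. Put $\mathcal U=(1-iG_Qq_1)^{-1}E_\lambda$. By \eqref{S} and the resolvent identity,
\[\Pi_\lambda(S_{q_1}-S_{q_2})\Pi_\lambda=iE_\lambda^*(1-iq_2G_Q)^{-1}q\,\mathcal U.\]
Since $\mathcal U=E_\lambda+iG_Qq_1\mathcal U$, the operator in the lemma equals
\begin{equation}\label{two}
-(E_\lambda^*qG_Q)\,q_1\mathcal U-(E_\lambda^*q_2G_Q)(1-iq_2G_Q)^{-1}(q\,\mathcal U).
\end{equation}

We first estimate the factors containing $\mathcal U$. By \eqref{smooth}, $\norm{\mathcal U}\leq C\lambda^{-1/2}$. As an operator on the Fourier transform of the initial state, $\mathcal U$ has kernel $(2\pi)^{-n/2}u_\xi(t,x)$ for $\lambda\leq|\xi|\leq4\lambda$ and $(t,x)\in Q$. Here
\[u_\xi=e_\xi+\sum_{m\geq1}(iGq_1)^me_\xi\]
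is the exact solution with leading term $e_\xi$. The flow $e^{it\Delta}$ preserves the total variation of the spatial Fourier transform. By \eqref{wiener}, the $m$-th term is therefore, at each time, the Fourier transform of a measure of total variation at most $C^m/m!$. Hence $|u_\xi|\leq C$, and $\norm{q\,\mathcal U}_2\leq C\lambda^{n/2}\norm q_{L^2}$.

For the remaining factors, let $g$ be $q$ or $q_2$, and put $g^{t'}=g\1_{\{t>t'\}}$. By Fubini's theorem,
\[E_\lambda^*gG_QF=\int_0^T\Pi_\lambda A_{g^{t'}}e^{-it'\Delta}F(t')\,dt',\qquad F\in L^2(Q).\]
With $g=q$, Lemma \ref{L4} and \eqref{low} give
\[\norm{E_\lambda^*qG_Q}_2^2\leq\int_0^T\norm{\Pi_\lambda A_{q^{t'}}}_2^2\,dt'\leq C\lambda^{n-1}\norm q_{L^2}^2.\]
With $g=q_2$, estimate \eqref{smooth} gives $\norm{\Pi_\lambda A_{g^{t'}}\1_{\{|D|\geq\lambda/2\}}}\leq C\lambda^{-1}$, while \eqref{wiener} gives
\[\norm{\Pi_\lambda A_{g^{t'}}\1_{\{|D|<\lambda/2\}}}\leq C\int_0^T\int_{|\zeta|\geq\lambda/2}|\mathcal F_xq_2|\,d\zeta\,dt\leq C\lambda^{-1}.\]
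Thus $\norm{E_\lambda^*q_2G_Q}\leq C\lambda^{-1}$. Inserting these bounds in \eqref{two} proves the lemma.
\end{proof}

To pass from the operator norm to the Hilbert--Schmidt norm, we count the solutions which meet $Q$.

\begin{lemma}\label{L8}
For $\lambda\geq1$ there is an orthogonal projection $P$ on $L^2(\R^n)$, of rank at most $C\lambda^{n+1}$, such that $\norm{E_\lambda(1-P)}\leq C\lambda^{-1}$.
\end{lemma}

\begin{proof}
Let $(t,x)\in Q$ and $|\xi|\leq4\lambda$. In $e_\xi=e^{ix\cdot\xi}e^{-it|\xi|^2}$ replace the two exponentials by their Taylor polynomials of degrees $m_1=\lceil C_1\lambda\rceil$ and $m_2=\lceil C_1\lambda^2\rceil$. If $C_1=C_1(R,T)$ is large, the error is at most $C2^{-\lambda}$.

Write $\xi=(\xi'',\xi_n)$ and substitute $\xi_n^2=|\xi|^2-|\xi''|^2$. As a function of $\xi$, the approximation then lies in the span of the functions $g(\xi'')\xi_n^e|\xi|^{2j}$, where $g$ is a polynomial of degree at most $m_1$, $e\in\{0,1\}$ and $j\leq m_1+m_2$. This span has dimension at most $C\lambda^{n+1}$.

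Hence $E_\lambda$ differs in norm by at most $C\lambda^{n/2}2^{-\lambda}$ from an operator of rank at most $C\lambda^{n+1}$. We let $1-P$ be the projection onto the null space of that operator.
\end{proof}

\begin{proof}[Proof of estimate \eqref{sharp}]
By \eqref{hsE} and Lemma \ref{L8},
\[\norm{\Pi_\lambda A_q\Pi_\lambda(1-P)}_2\leq\norm{E_\lambda^*q}_2\norm{E_\lambda(1-P)}\leq C\lambda^{\frac n2-1}\norm q_{L^2}.\]
We also have $\norm{\Pi_\lambda(S_{q_1}-S_{q_2})\Pi_\lambda P}_2\leq C\lambda^{\frac{n+1}2}\gamma$. Combining these bounds with Lemmas \ref{L7} and \ref{L4}, we find
\[\Big(\int_{\Omega_\lambda}\frac{|\hat q|^2}{|\zeta|}\,d\tau\,d\zeta\Big)^{\frac12}\leq C\big(\lambda\gamma+\lambda^{-\frac12}\norm q_{L^2}\big).\]

Let $\mu\geq1$, $\eta\in(0,1)$ and $\lambda=\mu/\eta$. The set $\{\eta\leq|\zeta|\leq\mu,\ |\tau|\leq\mu\}$ is contained in $\Omega_\lambda$. On this set, the $L^2$ norm of $\hat q$ is therefore at most
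\[C\big(\eta^{-1}\mu^{\frac32}\gamma+\eta^{\frac12}\norm q_{L^2}\big).\]
On $\{|\zeta|<\eta\}$ it is at most $C\eta^{n/2}\norm q_{L^2}$, by \eqref{low}.

On the remaining set $|(\tau,\zeta)|\geq\mu$. Extension by zero is bounded from $H^{1/4}((0,T)\times\R^n)$ to $H^{1/4}(\R^{1+n})$. By interpolation and Young's inequality, the norm of $\hat q$ on this set is at most
\[C\mu^{-\frac14}\norm q_{L^2}^{1-\frac1{4s}}\norm q_{H^s}^{\frac1{4s}}\leq\eta\norm q_{L^2}+C_\eta\mu^{-s}\norm q_{H^s}.\]
We add the three bounds and fix $\eta$ small enough to absorb the terms containing $\norm q_{L^2}$. This yields
\[\norm q_{L^2}\leq C\big(\mu^{\frac32}\gamma+\mu^{-s}\norm q_{H^s}\big),\qquad\mu\geq1.\]
If $0<\gamma\leq\norm q_{H^s}$, the choice $\mu^{s+3/2}=\norm q_{H^s}/\gamma$ gives \eqref{sharp}. If $\gamma=0$ we let $\mu\to\infty$. If $\gamma>\norm q_{H^s}$, then \eqref{sharp} is immediate.
\end{proof}

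\begin{proof}[Proof of optimality in Theorem \ref{T4}]
Fix a real $\chi\in C_0^\infty(Q)$ which equals one on the product of a time interval and a cube of side $2\pi/\ell$, for some $\ell>0$. For large $\mu$ let $Z=\ell\Z^n\cap[\mu,2\mu]^n$. With independent uniform signs $\epsilon_\zeta$, put
\[g=\mu^{-\frac n2}\sum_{\zeta\in Z}\epsilon_\zeta g_\zeta,\qquad g_\zeta(t,x)=\chi(t,x)\cos(\zeta\cdot x).\]
The cosines are orthogonal on each period cube. Hence, for every choice of signs,
\begin{equation}\label{size}
\norm g_{L^2}\geq c,\qquad\norm g_{H^s}\leq C\mu^s.
\end{equation}
Khintchine's inequality gives $\mathbb E\norm g_X\leq C\,\mathbb E\norm g_{L^{n+1}(Q)}\leq C$.

The operators $A_\zeta:=A_{g_\zeta}$ are self-adjoint. By \eqref{ker}, their kernels are bounded by $C(k_\zeta+k_{-\zeta})$, where
\[k_\zeta(\xi,\xi')=\jb{|\xi|^2-|\xi'|^2}^{-3}\jb{\xi-\xi'-\zeta}^{-n-2}.\]
We claim that, uniformly in $\xi'$,
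\begin{equation}\label{schur}
\int k_\zeta(\xi,\xi')\,d\xi\leq C\mu^{-1}\quad(\zeta\in\pm Z),\qquad\sum_{\zeta\in\pm Z}\int k_\zeta(\xi,\xi')\,d\xi\leq C\mu^{n-2}.
\end{equation}
Put $z=\xi'+\zeta$. If $|z|\geq\mu/4$, the first bound follows from \eqref{shell} with $\rho=1$. If $|z|<\mu/4$, then $|\xi'|\geq3\mu/4$, so every $\xi$ satisfies $|\xi-z|\geq\mu/4$ or $|\xi'|^2-|\xi|^2\geq\mu^2/4$. Each factor of $k_\zeta$ has one more power of decay than \eqref{shell} requires, and this supplies the factor $\mu^{-1}$. The second bound follows from \eqref{shell} with $\rho=\mu$, because
\[\sum_{\zeta\in\pm Z}\jb{\xi-\xi'-\zeta}^{-n-2}\leq C\Big\langle\frac{\xi-\xi'}\mu\Big\rangle^{-n-1}.\]

Let $H=\mu^{-n}\sum_{\zeta\in Z}A_\zeta^2$. Schur's test and \eqref{schur} give $\norm H\leq C\mu^{-n}\mu^{-1}\mu^{n-2}=C\mu^{-3}$. By \eqref{weak}, $\norm H_{n+1}\leq C\max_\zeta\norm{A_\zeta}_{2n+2}^2\leq C$.

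The noncommutative Khintchine inequality \cite{LP} states that, for self-adjoint operators and $2\leq r<\infty$,
\[\mathbb E\Big\|\sum\epsilon_\zeta A_\zeta\Big\|_r\leq C_r\Big\|\Big(\sum A_\zeta^2\Big)^{\frac12}\Big\|_r.\]
For $r>2n+2$ it follows that
\[\mathbb E\norm{A_g}\leq C_r(\tr H^{r/2})^{\frac1r}\leq C_r\mu^{-\frac32+\frac{3(n+1)}r}.\]
By Markov's inequality we can fix the signs so that $\norm g_X\leq C$ and $\norm{A_g}\leq C_r\mu^{-\frac32+\frac{3(n+1)}r}$.

Take $q_2=0$ and $q_1=c_0\mu^{-s}g$, with $c_0>0$ independent of $\mu$ and so small that $\norm{q_1}_{H^s}\leq B$. By \eqref{size}, $\norm{q_1}_{L^2}\geq c\mu^{-s}$. Since $s>\frac32$, Lemma \ref{L3} gives
\[\norm{U_{q_1}-U_0}\leq\norm{A_{q_1}}+C\mu^{-2s}\leq C_r\mu^{-s-\frac32+\frac{3(n+1)}r}.\]
Letting $\mu\to\infty$, we see that an estimate with exponent $\vartheta$ forces $\vartheta\big(s+\frac32-\frac{3(n+1)}r\big)\leq s$. Letting $r\to\infty$ gives $\vartheta\leq\frac{2s}{2s+3}$, and Theorem \ref{T4} is proved.
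\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BBGL} J. Bennett, N. Bez, S. Guti\'errez and S. Lee, \emph{On the Strichartz estimates for the kinetic transport equation}, Comm. Partial Differential Equations 39 (2014).
\bibitem{BHLNS} N. Bez, Y. Hong, S. Lee, S. Nakamura and Y. Sawano, \emph{On the Strichartz estimates for orthonormal systems of initial data with regularity}, Adv. Math. 354 (2019).
\bibitem{BP} D. Bulger and A. Pushnitski, \emph{The spectral density of the scattering matrix for high energies}, Comm. Math. Phys. 316 (2012).
\bibitem{CCPZ} M. Ca\~nizares, P. Caro, I. Parissis and T. Zacharopoulos, \emph{The initial-to-final-state inverse problem with critically-singular potentials}, arXiv:2602.12122.
\bibitem{CZ} M. Ca\~nizares and T. Zacharopoulos, \emph{Stability estimates for the initial-to-final-state inverse problem}, arXiv:2609.00257.
\bibitem{CR} P. Caro and A. Ruiz, \emph{An inverse problem for data-driven prediction in quantum mechanics}, J. Math. Phys. 65 (2024).
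\bibitem{Ch} M. Christ, \emph{Estimates for the $k$-plane transform}, Indiana Univ. Math. J. 33 (1984).
\bibitem{Cw} M. Cwikel, \emph{Weak type estimates for singular values and the number of bound states of Schr\"odinger operators}, Ann. of Math. 106 (1977).
\bibitem{EW} V. Enss and R. Weder, \emph{The geometrical approach to multidimensional inverse scattering}, J. Math. Phys. 36 (1995).
\bibitem{FLLS} R. L. Frank, M. Lewin, E. H. Lieb and R. Seiringer, \emph{Strichartz inequality for orthonormal functions}, J. Eur. Math. Soc. 16 (2014).
\bibitem{FS} R. L. Frank and J. Sabin, \emph{Restriction theorems for orthonormal functions, Strichartz inequalities, and uniform Sobolev estimates}, Amer. J. Math. 139 (2017).
\bibitem{FS2} R. L. Frank and J. Sabin, \emph{The Stein--Tomas inequality in trace ideals}, S\'eminaire Laurent Schwartz (2015--2016).
\bibitem{J} Q. Jia, \emph{Determining potentials from the scattering map of the time-dependent Schr\"odinger equation}, arXiv:2606.26581.
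\bibitem{KeT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
\bibitem{KS} Y. Kian and E. Soccorsi, \emph{H\"older stably determining the time-dependent electromagnetic potential of the Schr\"odinger equation}, SIAM J. Math. Anal. 51 (2019).
\bibitem{KT} Y. Kian and A. Tetlow, \emph{H\"older stable recovery of time-dependent electromagnetic potentials appearing in a dynamical anisotropic Schr\"odinger equation}, arXiv preprint, January 2019.
\bibitem{LP} F. Lust-Piquard, \emph{In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$}, C. R. Acad. Sci. Paris S\'er. I 303 (1986).
\bibitem{Si} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., 2005.
\end{thebibliography}

\end{document}
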